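\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[On $L^3$ bounded solutions of the Boltzmann equation]
{On $L^3$ bounded solutions of the hard sphere Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded solution of the three-dimensional Boltzmann equation,
for hard spheres or for hard potentials with bounded angular kernel, cannot
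break down while its velocity-weighted $L^3_{x,v}$ norm stays bounded. This norm
is critical for the scaling in space and time, and no smallness is assumed. The
result is a kinetic counterpart of the theorem of Escauriaza, Seregin and
\v{S}ver\'ak for the Navier--Stokes equations. At a finite breakdown time the
norm must grow at least like a power of a double logarithm along a sequence of
times. In the whole space, a solution with decaying data and bounded critical
norm is global and scatters.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the Boltzmann equation
\begin{equation}
\label{eq:BE}
(\partial_t+v\cdot\nabla_x)f=Q^+(f,f)-Q^-(f,f)
\end{equation}
for a density $f(t,x,v)\geq0$, where $v\in\R^3$ and $x$ ranges over
$\Omega=\R^3$ or $\Omega=\T^3=\R^3/\mathbb{Z}^3$. The \emph{gain term} is
\[
Q^+(g,h)=\int_{\R^3\times\Sp}|v-v_*|^\gamma\,
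\beta\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big)\,g(v')h(v_*')\,dv_*\,d\sigma,
\]
with
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad
v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma.
\]
We assume throughout that $0<\gamma\leq1$, and that $\beta\geq0$ is a bounded
Borel function with $\int_{\Sp}\beta(\sigma\cdot e)\,d\sigma=1$ for unit vectors
$e$. The \emph{loss term} is then
\[
Q^-(g,h)=g\,\nu_h,\qquad \nu_h(v)=\int_{\R^3}|v-v_*|^\gamma h(v_*)\,dv_*.
\]
\emph{Hard spheres} are the case $\gamma=1$, $\beta=(4\pi)^{-1}$.

Large data give rise to global renormalized solutions \cite{DL}, but it is not
known whether a bounded, rapidly decaying solution of (\ref{eq:BE}) can break
down in finite time. Recently, Zhu \cite{Zhu} excluded breakdown for hard
spheres in one space dimension, while Jiang, Shao, Wei, Zhang and Zhou
\cite{JSWZZ} constructed singularities for $\sqrt3<\gamma\leq2$. For the kernels
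above it is therefore natural to ask which norms must diverge at a singularity.
We answer this question for the critical Lebesgue norm.

\subsection{Scale invariance.}

If $f$ solves (\ref{eq:BE}) in the whole space, then so does
\[
f^{(\lambda)}(t,x,v)=\lambda f(\lambda t,\lambda x,v),\qquad\lambda>0.
\]
For any weight $w(v)$, the norm of $wf$ in $L^r_tL^p_{x,v}$ is invariant exactly
when $\frac1r+\frac3p=1$. The case $(r,p)=(\infty,3)$ differs from all the
others. When $r<\infty$, a finite norm becomes small on short time intervals,
which opens the way to a perturbative argument. A bound in $L^\infty_tL^3_{x,v}$
gives no such smallness, and it is compatible with the concentration of a fixed
profile at any rate.

For the Navier--Stokes equations, the corresponding endpoint problem was solved
by Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}, and Tao \cite{Tao} obtained a
triple logarithmic rate. For dispersive equations, global existence and
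scattering under a bound on the critical norm go back to Kenig and Merle
\cite{KM}. The proof in \cite{ESS} uses parabolic smoothing and backward
uniqueness for the heat operator. Neither tool is available for (\ref{eq:BE}).

\subsection{Summary of results.}

We show that breakdown at a time $T^*<\infty$ forces
\[
\limsup_{t\to T^*}\nm{\jb v^6f(t)}_{L^3_{x,v}}=\infty,
\]
with a double logarithmic rate. In particular, no singularity can have the form
\[
f(t,x,v)=\lambda(t)\,g\big(t,\lambda(t)(x-x(t)),v\big)
\]
with $\jb v^6g(t)$ bounded in $L^3$, whatever the functions $\lambda(t)$ and
$x(t)$. In the whole space we also show that decaying solutions with bounded
critical norm scatter.

Our starting point is the method of Chen, Denlinger and Pavlovi\'c
\cite{CDP21,CDP22} for the two-dimensional equation with constant kernel. They
discard the loss term to obtain an \emph{upper envelope}, as in the scheme of
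Kaniel and Shinbrot \cite{KS}. They then control the envelope at critical
scaling by setting the convolutive structure of $Q^+$ against the dispersion of
free transport. We use an envelope of this kind to locate the collisions
responsible for any growth of $f$. The new step is a \emph{lower} bound, showing
that these collisions leave a trace in the critical norm at all later times.

\subsection{Comparison with earlier work.}

Critical Lebesgue spaces entered the small data theory with Ars\'enio
\cite{Ars}. For small data in three dimensions, see He, Jiang, Kuo and Liang
\cite{HJKL}, Chen, Shen and Zhang \cite{CSZ}, and, for hard spheres in
$L^1$-based critical spaces, Niesdroy \cite{Nie}. For large data, \cite{CDP22}
characterizes breakdown in its model by the divergence of
$\int\Vert Q^+(f,f)\Vert_{L^2}\,dt$. That paper leaves open whether the critical
norm of $f$ itself diverges, and it does not treat hard spheres.

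The large data criteria known to us in three dimensions involve a supremum in
$x$. Without angular cutoff, Imbert and Silvestre \cite{IS} obtain regularity
from pointwise bounds on the macroscopic densities; see also \cite{HST}. With or
without cutoff, Golding, Henderson and Silvestre \cite{GHS} keep the mass and
energy densities bounded as long as $\jb v^{3+\gamma}f\in L^1_tL^\infty_{x,v}$,
which is the opposite end of the critical line. For cutoff hard potentials on
the torus, He, Jiang, Kim, Lee and Park \cite{HJKLP} derive pointwise bounds and
relaxation from a uniform weighted $L^1_vL^\infty_x$ bound. Some self-similar
scenarios were excluded in \cite{BGS} and, for the planar Broadwell model, in
\cite{BF}. As far as we know, ours is the first continuation criterion for a
spatially inhomogeneous Boltzmann equation that asks only for a bound, of
arbitrary size, in a critical Lebesgue norm at each time.

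\section{Organization of this paper}

Section \ref{sec:notation} fixes notation and Section \ref{sec:main} states the
main theorem. Section \ref{sec:gain} contains two estimates for $Q^+$, and
Section \ref{sec:envelope} introduces the upper envelope. In Section
\ref{sec:sources} we show that growth of the envelope produces a region of
intense collisions, which we call a source. In Section \ref{sec:escape} we bound
from below the contribution of a source to the $L^3$ norm. Section
\ref{sec:apriori} counts sources and proves the a priori bound. The two parts of
the main theorem follow in Sections \ref{sec:partI} and \ref{sec:partII}. The
local theory is in Appendix \ref{app:lwp}.

\section{Notation}
\label{sec:notation}

We write $\jb v^2=1+|v|^2$ and $\mathcal T(t)h(x,v)=h(x-tv,v)$. Balls $B(x,r)$
are closed, and $|E|$ is the Lebesgue measure of $E$. The space $L^\infty_N$
consists of the Borel functions on $\Omega\times\R^3$ with
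\[
\nm h_N=\sup_{x,v}\jb v^N|h(x,v)|<\infty.
\]
The notation $X\lesssim Y$ means $X\leq CY$. Unless stated otherwise, $C$ depends
only on $\gamma$ and $\beta$, and $C_N$ depends also on $N$. We fix
\[
\delta=\frac{\gamma}{24},\qquad q=\frac{3}{1+\delta}.
\]
To a function $f\geq0$ we attach four functions of $(t,x)$:
\[
\rho_f=\nm f_{L^1_v},\qquad a_f=\nm f_{L^{3/2}_v},\qquad
b_f=\nm{\jb v^6f}_{L^3_v},\qquad c_f=\big\Vert\jb v^{13/4}f\big\Vert_{L^q_v}.
\]
The subscript is dropped, also from $\nu_f$, when $f$ is understood. H\"older's
inequality gives, for $U\geq1$ and $N\geq8$,
\begin{equation}
\label{eq:holder}
\begin{gathered}
a\lesssim b,\qquad a^2\leq\rho b,\qquad b+c\lesssim\nm f_N,\qquad
\int_{|v|>U}\jb vf\,dv\lesssim U^{-3}b,\\
\jb v^{-1}\nu(v)\lesssim\int\jb{v_*}f(v_*)\,dv_*\lesssim\min(b,c).
\end{gathered}
\end{equation}
We also use the standard identity $\int Q^+(f,f)\,dv=\int f\nu_f\,dv$.

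\section{Main result}
\label{sec:main}

\subsection{Preliminary remarks.}

The argument can be pictured as follows. Suppose the density reaches a new, high
level $1/r$. The envelope shows that, shortly before, a mass of order $r^2$ has
collided in a space-time region of diameter about $r$. The outgoing particles
occupy a phase space volume of order $r^3$, so their $L^3$ norm is of order one,
independently of $r$. Free transport preserves this norm. Since densities are
non-negative, the cubes of the norms from different events add up. A bound on
the $L^3$ norm should therefore limit the number of events.

The obstacle is that outgoing particles collide again. The $L^3$ bound allows a
fixed amount of absorption on each dyadic scale. By itself this would leave only
a small power of $r/t$ of the particles after a time $t$, which is too few.
However, mass is conserved, so the mass met at each scale was already present
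near that scale when the particles left. The $L^3$ bound at that one time then
shows that most scales are almost transparent.

Tracing concentration backwards, and summing its contributions to the critical
norm at a later time, is also the strategy of Tao \cite{Tao}. Here positivity
and mass conservation take the place of his Carleman inequalities. The counting
argument in Section \ref{sec:apriori} is in the spirit of Bourgain's \cite{Bou}.

\subsection{Results.}

The number $N_0$, which depends only on the kernel, is fixed after Lemma
\ref{lem:tail}. From now on $N\geq N_0$.

\begin{definition}
A \emph{solution} on $[0,T)$ is a Borel function $f\geq0$ such that
$\nm{f(t)}_N$ is bounded on compact subintervals and, at every point,
\[
f(t)=\mathcal T(t)f_0+\int_0^t\mathcal T(t-s)\big(Q^+(f,f)-Q^-(f,f)\big)(s)\,ds.
\]
\end{definition}

Every $0\leq f_0\in L^\infty_N$ has a unique maximal solution, on an interval
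$[0,T^*)$. If $T^*<\infty$, then $\nm{f(t)}_N\to\infty$ as $t\to T^*$
(Proposition \ref{prop:lwp}). Vacuum regions are allowed.

\begin{theorem*}
\emph{(Main Theorem, Part One)}
There is a number $\alpha>0$, depending only on the collision kernel, with the
following property. Let $\Omega$ be $\R^3$ or $\T^3$, and let $f$ be the maximal
solution with data $0\leq f_0\in L^\infty_N$. If $T^*<\infty$, then
\begin{equation}
\label{eq:rate}
\limsup_{t\to T^*}\;
\frac{\nm{\jb v^6f(t)}_{L^3(\Omega\times\R^3)}}
{\big(\log\log\frac1{T^*-t}\big)^{\alpha}}=\infty.
\end{equation}
In particular, $T^*=\infty$ whenever
\begin{equation}
\label{eq:ESS}
\sup_{0\leq t<T^*}\nm{\jb v^6f(t)}_{L^3(\Omega\times\R^3)}<\infty.
\end{equation}
\end{theorem*}

\begin{theorem*}
\emph{(Main Theorem, Part Two)}
Let $\Omega=\R^3$ and $0\leq f_0\leq M\jb x^{-4}\jb v^{-N}$ for some $M>0$. If
the maximal solution satisfies (\ref{eq:ESS}), then it is global and
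$\sup_{t\geq0}\nm{f(t)}_N<\infty$. Moreover, there exists
$f_{+\infty}\in L^\infty_N$ such that
\[
\lim_{t\to+\infty}\nm{f(t)-\mathcal T(t)f_{+\infty}}_{N-1}=0.
\]
\end{theorem*}

\begin{remark}
The theorem does not decide whether breakdown occurs. We also do not show that
the critical norm tends to infinity along \emph{all} times, as Seregin
\cite{Ser} did for Navier--Stokes. The power $6$ is a convenient choice and is
not claimed to be optimal.
\end{remark}

\section{Estimates for the gain term}
\label{sec:gain}

\subsection{Carleman's representation.}

Put $v'=v+y$ and $v_*'=v+z$. Then $y\perp z$, $|v-v_*|^2=|y|^2+|z|^2$, and
\cite{Car}
\[
|v-v_*|\,dv_*\,d\sigma=4\,\delta_0(y\cdot z)\,dy\,dz=4|z|^{-1}\,d\pi(y)\,dz,
\]
where $d\pi$ is the area measure on the plane $z^\perp$. For $g,h\geq0$ define
\[
Q^>(g,h)(v)=4\nm\beta_{L^\infty}\iint_{|v+y|\geq|v+z|}
g(v+y)h(v+z)\big(|y|^2+|z|^2\big)^{\frac{\gamma-1}2}\delta_0(y\cdot z)\,dy\,dz,
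\]
so that $g$ is evaluated at the larger velocity. Then
\begin{equation}
\label{eq:split}
Q^+(g,h)\leq Q^>(g,h)+Q^>(h,g).
\end{equation}
On the domain of integration, conservation of energy and $y\perp z$ give
\begin{equation}
\label{eq:fast}
|v|^2\leq2|v+y|^2,\qquad\big(|y|^2+|z|^2\big)^{1/2}=|y-z|\leq2|v+y|.
\end{equation}

\subsection{The basic estimate.}

Lions \cite{Lions} observed that $Q^+$ smooths like a Radon transform. We need
only the following classical fact. Let $\mathcal R$ denote integration over great
circles of $\Sp$. By the Funk--Hecke formula \cite{Gro}, $\mathcal R$ multiplies
spherical harmonics of degree $l$ by $2\pi P_l(0)$, and
$|P_l(0)|\lesssim(1+l)^{-1/2}$. Hence $\mathcal R$ maps $L^2(\Sp)$ into
$H^{1/2}(\Sp)\subset L^4(\Sp)$, and
\begin{equation}
\label{eq:funk}
\iint_{\Sp\times\Sp}\phi(e_1)\psi(e_2)\,\delta_0(e_1\cdot e_2)\,de_1\,de_2
\lesssim\nm\phi_{L^2(\Sp)}\nm\psi_{L^{4/3}(\Sp)}.
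\end{equation}

\begin{proposition}
\label{prop:basic}
There is a constant $C_0$ such that, for all $f\geq0$ and all $v$,
\[
\jb v^{9/2}Q^+(f,f)(v)\leq C_0\,a_f^{1+\delta}\,b_f^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Let $g=\jb v^{11/2}f$. By (\ref{eq:split}), (\ref{eq:fast}) and
$0\leq\gamma-\delta\leq1$, the left side is at most a constant times
\[
J=\iint g(v+y)f(v+z)\big(|y|^2+|z|^2\big)^{\frac{\delta-1}2}
\delta_0(y\cdot z)\,dy\,dz.
\]
Set $q_1=\frac3{1+2\delta}\geq2$ and $q_2=\frac3{2-\delta}\geq\frac43$, and define
\[
\Phi(r)=r^{3/q_1}\nm{g(v+r\,\cdot)}_{L^{q_1}(\Sp)},\qquad
\Psi(r)=r^{3/q_2}\nm{f(v+r\,\cdot)}_{L^{q_2}(\Sp)}.
\]
The norm of $\Phi$ in $L^{q_1}(dr/r)$ is $\nm g_{L^{q_1}_v}$, and the norm of
$\Psi$ in $L^{q_2}(dr/r)$ is $\nm f_{L^{q_2}_v}$. In polar coordinates
$y=r_1e_1$, $z=r_2e_2$ we have
\[
\delta_0(y\cdot z)\,dy\,dz=r_1r_2\,\delta_0(e_1\cdot e_2)\,de_1\,de_2\,dr_1\,dr_2.
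\]
Thus (\ref{eq:funk}) gives
\[
J\lesssim\iint k\Big(\frac{r_1}{r_2}\Big)\Phi(r_1)\Psi(r_2)\,
\frac{dr_1}{r_1}\frac{dr_2}{r_2},\qquad
k(u)=u^{1-2\delta}(1+u^2)^{\frac{\delta-1}2}.
\]
Since $k(u)\leq\min(u^{1-2\delta},u^{-\delta})$, the kernel lies in every
$L^p(du/u)$. Also $\frac1{q_1}+\frac1{q_2}\geq1$. Young's inequality on the
multiplicative group yields $J\lesssim\nm g_{L^{q_1}_v}\nm f_{L^{q_2}_v}$.
Finally $6(1-2\delta)\geq\frac{11}2$, so H\"older's inequality gives
\[
\nm g_{L^{q_1}_v}\leq a_f^{2\delta}b_f^{1-2\delta},\qquad
\nm f_{L^{q_2}_v}\leq a_f^{1-\delta}b_f^{\delta}.\qedhere
\]
\end{proof}

\subsection{Large velocities.}

For a high polynomial weight, the leading part of the gain term can be absorbed
by the loss term. This mechanism is well known; see \cite{Car,Ark,GPV} and
\cite[Lemma 4.1]{Zhu}. We need the following version.

\begin{lemma}
\label{lem:tail}
For $N\geq16$ and $g,h\geq0$,
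\[
\jb v^NQ^>(g,h)\leq\nm g_N\Big(\frac CN\,\nu_h+C_Nc_h\Big),
\]
where $C$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $\Pi_u$ be the plane through $v$ orthogonal to $u-v$. Since $\gamma\leq1$,
\[
Q^>(g,h)(v)\lesssim\nm g_N\int h(u)|u-v|^{\gamma-2}S(u)\,du,\qquad
S(u)=\int_{w\in\Pi_u,\ |w|\geq|u|}\jb w^{-N}d\pi(w).
\]
Suppose first that $\jb u\leq N^{-1/2}\jb v$. Then $|u-v|\geq\frac34\jb v$. The
vectors $u$ and $v$ have the same component parallel to $\Pi_u$, so the distance
$d$ from $\Pi_u$ to the origin satisfies $d^2\geq|v|^2-|u|^2$. Hence
$1+d^2\geq(1-N^{-1})\jb v^2$ and
\[
S(u)\leq\frac{2\pi}{N-2}(1+d^2)^{1-N/2}\leq\frac CN\jb v^{2-N}
\leq\frac CN|u-v|^2\jb v^{-N}.
\]
This region gives the first term.

If $\jb u>N^{-1/2}\jb v$, we use $\jb w^2\geq\jb v^2/2$, from (\ref{eq:fast}), to
get
\[
S(u)\leq C_N\jb v^{2-N}\leq C_N\jb u^2\jb v^{-N}.
\]
It remains to note that $\jb u^{-5/4}|u-v|^{\gamma-2}$ is bounded in $L^{q'}_u$,
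uniformly in $v$, where $q'=\frac3{2-\delta}$. By rearrangement it suffices to
check $v=0$, and there $(2-\gamma)q'<3<(\frac{13}4-\gamma)q'$.
\end{proof}

We fix $N_0\geq18$ so that $C/N\leq\frac18$ in Lemma \ref{lem:tail} for all
$N\geq N_0-2$. Integrating along characteristics, every solution satisfies
\begin{equation}
\label{eq:exp}
f(t)=\mathcal T(t)\big[e^{-\Lambda_t(0)}f_0\big]
+\int_0^t\mathcal T(t-s)\big[e^{-\Lambda_t}Q^+(f,f)\big](s)\,ds,
\end{equation}
where the \emph{optical depth} is
\[
\Lambda_t(s,y,v)=\int_0^{t-s}\nu(s+\tau,y+\tau v,v)\,d\tau.
\]

\begin{lemma}
\label{lem:gronwall}
Let $f$ be a solution on $[0,T)$, $T\leq\infty$, and suppose that
$c_f(t,x)\leq m(t)$ for some $m\in L^1(0,T)$. Then
$\sup_{t<T}\nm{f(t)}_N<\infty$.
\end{lemma}

\begin{proof}
Let $Y(t)=\sup_{s\leq t}\nm{f(s)}_N$. By (\ref{eq:split}) and Lemma
\ref{lem:tail},
\[
\jb v^NQ^+(f,f)\leq Y\big(\tfrac14\nu+C_Nm\big).
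\]
The integral of $\nu e^{-\Lambda_t}$ along a characteristic is at most one. So
(\ref{eq:exp}) gives
\[
Y(t)\leq Y(0)+\tfrac14Y(t)+C_N\int_0^tm(s)Y(s)\,ds,
\]
and Gronwall's inequality applies.
\end{proof}

\section{The upper envelope}
\label{sec:envelope}

\subsection{Standing assumptions.}
\label{ssec:standing}

In Sections \ref{sec:envelope}--\ref{sec:apriori}, $f$ is a solution on $[0,T)$,
where $T\leq\infty$ if $\Omega=\R^3$ and $T\leq1$ if $\Omega=\T^3$. We are given
a number $A\geq2$ and a continuous function $K_0$ such that, for $0\leq t<T$,
\begin{equation}
\label{eq:standing}
\nm{b(t)}_{L^3(\Omega)}\leq A,\qquad
\sup_x\nm{\mathcal T(t)f_0(x,\cdot)}_{L^{3/2}_v}\leq K_0(t)\leq\frac A{1+t}.
\end{equation}
We write $X\lessapprox Y$ for $X\leq A^CY$. Since $A\geq2$, this notation absorbs
constant factors. We abbreviate $Q^+(f,f)$ to $Q^+$.

\subsection{Dispersion.}

The next lemma is the simplest form of the dispersive estimate of Castella and
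Perthame \cite{CaP}.

\begin{lemma}
\label{lem:disp}
Let $1\leq p\leq3$, $jp>3$, $0<\tau<T$ and $x\in\Omega$. With constants depending
also on $j$ and $p$,
\begin{equation}
\label{eq:disp}
\nm{\jb v^{-j}h(x-\tau v)}_{L^p_v}\lesssim\tau^{-3/p}\nm h_{L^p(\Omega)}.
\end{equation}
Moreover, for $0\leq s<T$,
\begin{align}
\label{eq:near}
\nm{\jb v^{-j}b(s,x-\tau v)^{1-\delta}}_{L^p_v}&\lesssim A\tau^{\delta-1},\\
\label{eq:far}
\big\Vert\jb v^{-5/2}b(s,x-\tau v)^2\big\Vert_{L^{3/2}_v}&\lesssim A^2\tau^{-2}.
\end{align}
\end{lemma}

\begin{proof}
For (\ref{eq:disp}), substitute $y=x-\tau v$. On the torus, use in addition that
$\sum_{n\in\mathbb Z^3}\jb{(z+n)/\tau}^{-jp}$ is bounded uniformly in $z$ and
$\tau\leq1$. The bound (\ref{eq:far}) is a special case. For (\ref{eq:near}),
H\"older's inequality for the finite measure $\jb v^{-jp}dv$ bounds the left side
by a constant times
$\Vert\jb v^{-jp/3}b(s,x-\tau v)\Vert_{L^3_v}^{1-\delta}$. By (\ref{eq:disp})
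this is $\lesssim(A/\tau)^{1-\delta}$.
\end{proof}

\subsection{The envelope.}

Let $G=C_0a^{1+\delta}b^{1-\delta}$, and note that $G\lesssim b^2$. Discarding the
loss term and applying Proposition \ref{prop:basic}, we obtain
\begin{equation}
\label{eq:envelope}
f(t,x,v)\leq f_0(x-tv,v)+\jb v^{-9/2}\int_0^tG(s,x-(t-s)v)\,ds.
\end{equation}
We measure the right side by
\[
K(t)=K_0(t)+\sup_x\int_0^tI(s;t,x)\,ds,\qquad
I(s;t,x)=\big\Vert\jb v^{-9/2}G(s,x-(t-s)v)\big\Vert_{L^{3/2}_v}.
\]

\begin{lemma}
\label{lem:envelope}
The function $K$ is continuous on $[0,T)$, and $a(t,x)\leq K(t)$. Furthermore,
\begin{equation}
\label{eq:cbound}
c(t,x)\leq C\nm{f_0}_N+CA\int_0^tK(s)^{1+\delta}(t-s)^{\delta-1}\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Both bounds follow from (\ref{eq:envelope}) and Minkowski's inequality. For
(\ref{eq:cbound}) we use (\ref{eq:near}) with $p=q$ and $j=\frac54$.

For the continuity, write $I(s;t,x)$ as the $L^{3/2}(\R^3_z)$ norm of
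$k_{t-s}(z)G(s,x-z)$, where $k_\tau(z)=\tau^{-2}\jb{z/\tau}^{-9/2}$. The map
$\tau\mapsto k_\tau$ is continuous and bounded from $(0,\infty)$ to $L^{3/2}$,
and $G$ is bounded on compact time intervals. By dominated convergence,
$\int_0^tI\,ds$ is continuous in $t$, uniformly in $x$.
\end{proof}

\section{Sources}
\label{sec:sources}

\begin{definition}
Let $L,R\geq2$ be given. A \emph{source at time $t$ and scale $r$} is a Borel set
$E$ of points $(s,y,v)$ with $|E|\geq r^4/R$, contained for some $x\in\Omega$ in
the box
\[
\mathcal B=\big([t-Lr,t]\cap[0,t]\big)\times B(x,Rr)\times B(0,R),
\]
and such that, at every point of $E$,
\[
Q^+(s,y,v)\geq\frac1{Rr^2},\qquad\frac1{Rr}\leq a(s,y)\leq\frac2r.
\]
\end{definition}

\begin{proposition}
\label{prop:source}
There are numbers $L,R$, depending only on $A$ and the kernel, with
$2A\leq L\leq R\lessapprox1$ and the following property. If $0<t<T$, $r>0$, and
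\[
K(t)=\frac1r,\qquad K_0(t)\leq\frac1{4r},\qquad
K\leq\frac2r\ \text{ on }[t-Lr,t]\cap[0,t],
\]
then there is a source at time $t$ and scale $r$.
\end{proposition}

\begin{proof}
Choose $x$ with $\int_0^tI(s;t,x)\,ds\geq\frac1{2r}$, and write $\tau=t-s$. Let
$\ell\leq1\leq\Gamma$ be parameters. We bound the contributions to this integral
of five sets of $(s,v)$. The functions $a$ and $b$ are evaluated at
$(s,x-\tau v)$, and in (iii)--(v) we assume $\ell r\leq\tau\leq Lr$.
\begin{enumerate}
\item[(i)] The set $\tau\geq Lr$ contributes at most $CA^2L^{-1}r^{-1}$, by
$G\lesssim b^2$ and (\ref{eq:far}).
\item[(ii)] The set $\tau\leq\ell r$ contributes at most $CA\ell^\delta r^{-1}$,
by $a\leq2/r$ and (\ref{eq:near}).
\item[(iii)] The set $|v|>\Gamma$ contributes at most
$CA^2\ell^{-1}\Gamma^{-2}r^{-1}$, by (\ref{eq:far}) and
$\jb v^{-9/2}\leq\Gamma^{-2}\jb v^{-5/2}$.
\item[(iv)] The set $a<1/(\Gamma r)$ contributes at most
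$CAL^\delta\Gamma^{-1}r^{-1}$, by (\ref{eq:near}).
\item[(v)] On the set $b>\Gamma/r$ we have $a\leq2b/\Gamma$, hence
$G\lesssim b^2/\Gamma$. By (\ref{eq:far}) it contributes at most
$CA^2\ell^{-1}\Gamma^{-1}r^{-1}$.
\end{enumerate}
Choose $L\geq2A$, then $\ell$, then $\Gamma$, so that each contribution is at
most $\frac1{20r}$. This can be done with $L,\ell^{-1},\Gamma\lessapprox1$. The
remaining set contributes at least $\frac1{4r}$. On it, $(s,x-\tau v)$ belongs to
\[
E_0=\Big\{(s,y):\ s\geq0,\ \ell r\leq t-s\leq Lr,\ y\in B(x,\Gamma Lr),\
a\geq\frac1{\Gamma r},\ b\leq\frac\Gamma r\Big\}.
\]
On $E_0$ we have $G\lesssim\Gamma r^{-2}$. Apply (\ref{eq:disp}) to the indicator
functions of the time slices of $E_0$, and then H\"older's inequality in $s$:
\[
\frac1{4r}\lesssim\Gamma r^{-2}(\ell r)^{-2}(Lr)^{1/3}|E_0|^{2/3}.
\]
Thus $|E_0|\gtrapprox r^4$.

Now fix $(s,y)\in E_0$. By (\ref{eq:holder}),
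$\rho\geq a^2/b\geq\Gamma^{-3}r^{-1}$. Any ball of radius $\theta$ in velocity
carries mass at most $C\theta^2b\leq C\theta^2\Gamma/r$. This is at most $\rho/2$
if $\theta$ is a small constant times $\Gamma^{-2}$. Hence
$\nu\geq\theta^\gamma\rho/2$ for all $v$, and
\[
\int Q^+\,dv=\int f\nu\,dv\gtrapprox r^{-2},\qquad\text{while}\qquad
Q^+\lessapprox r^{-2}\jb v^{-9/2}.
\]
For suitable $V,\varepsilon^{-1}\lessapprox1$, each of the sets $\{|v|>V\}$ and
$\{|v|\leq V,\ Q^+<\varepsilon r^{-2}\}$ carries at most a quarter of
$\int Q^+dv$. By the upper bound on $Q^+$, the remaining velocities have measure
$\gtrapprox1$. So, for $R\lessapprox1$ large enough,
\[
E=\big\{(s,y,v):\ (s,y)\in E_0,\ |v|\leq R,\ Q^+\geq R^{-1}r^{-2}\big\}
\]
is a source.
\end{proof}

From now on, $L$ and $R$ are the numbers given by Proposition \ref{prop:source}.

\section{Escape from a source}
\label{sec:escape}

\subsection{Conservation of mass.}

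In this subsection and the next, functions on $\T^3$ are regarded as periodic
functions on $\R^3$, and balls are balls in $\R^3$. For either domain, if
$V\geq1$ and $0<\tau<T$, then at all times
\begin{equation}
\label{eq:ball}
\nm b_{L^3(B(y,3V\tau))}\lesssim AV,\qquad
\int_{B(y,3V\tau)}b\,dz\lesssim AV^3\tau^2.
\end{equation}
Indeed, on the torus $\tau\leq1$, so the ball meets $O(V^3)$ period cells.

\begin{lemma}
\label{lem:mass}
If $V\geq1$ and $0\leq s<s+\tau<T$, then
\[
\int_{B(y,V\tau)}\rho(s+\tau,z)\,dz\leq\int_{B(y,3V\tau)}\rho(s,z)\,dz
+\frac{CA\tau^2}V.
\]
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ on $(-\infty,1]$, vanish on $[2,\infty)$, and be affine in
between. For $s\leq t\leq s+\tau$ put
\[
\varphi(t,z)=\chi\Big(\frac{|z-y|-V(s+\tau-t)}{V\tau}\Big).
\]
Then $\varphi(t)$ is supported in $B(y,3V\tau)$, and $\varphi(s+\tau)=1$ on
$B(y,V\tau)$. Along characteristics,
\[
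(\partial_t+v\cdot\nabla_z)\varphi\leq\frac{(|v|-V)_+}{V\tau}\,
\mathbf 1_{B(y,3V\tau)}.
\]
Integrate (\ref{eq:BE}) against $\varphi$. The collision terms cancel. By
(\ref{eq:holder}) and (\ref{eq:ball}), the transport term contributes at most
$C\tau\,(V\tau)^{-1}\,V^{-3}\,AV^3\tau^2$.
\end{proof}

\subsection{The optical depth.}

Applying the $L^3$ bound at each time separately would give the next lemma with
a large constant in place of $\varepsilon$. The small coefficient is essential.

\begin{lemma}
\label{lem:depth}
Let $0<\varepsilon\leq1$, $0<r\leq H$, $s\geq0$ and $s+H<T$. For every $y$,
\[
\int_r^H\int_{|v|\leq R}\nu(s+\tau,y+\tau v,v)\,dv\,d\tau
\leq\varepsilon\log\frac Hr+\Big(\frac A\varepsilon\Big)^C.
\]
\end{lemma}

\begin{proof}
Let $U\geq1$ and $V\geq R$. By (\ref{eq:holder}), $\nu\lesssim R(U\rho+U^{-3}b)$
for $|v|\leq R$. Substitute $z=y+\tau v$, and use (\ref{eq:ball}) and Lemma
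\ref{lem:mass}:
\begin{align*}
\int_{|v|\leq R}\nu(s+\tau,y+\tau v,v)\,dv
&\lesssim\frac R{\tau^3}\int_{B(y,R\tau)}\big(U\rho+U^{-3}b\big)(s+\tau,z)\,dz\\
&\lesssim\frac{RU}{\tau^3}\int_{B(y,3V\tau)}\rho(s,z)\,dz
+\Big(\frac{ARU}V+\frac{AR^4}{U^3}\Big)\frac1\tau.
\end{align*}
Choose $U$ and then $V$, both at most $(A/\varepsilon)^C$, so that the last term
contributes at most $\varepsilon/(2\tau)$.

The first term involves only the single time $s$. By Fubini's theorem, H\"older's
inequality and (\ref{eq:ball}),
\begin{align*}
\int_r^H\frac1{\tau^3}\int_{B(y,3V\tau)}\rho(s,z)\,dz\,d\tau
&\lesssim V^2\int_{B(y,3VH)}\frac{\rho(s,z)}{\max(r,|z-y|)^2}\,dz\\
&\lesssim AV^3\Big(1+\log\frac{3VH}r\Big)^{2/3}.
\end{align*}
The exponent $\frac23$ is less than one. By Young's inequality, the first term
therefore contributes at most
$\frac\varepsilon2\log\frac Hr+(A/\varepsilon)^C$.
\end{proof}

\subsection{The lower bound.}

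Let $E$ be a source at time $t$, and let $t\leq t'<T$. The particles that were
emitted from $E$ and have not collided again by time $t'$ have density
\begin{equation}
\label{eq:gE}
g_E=\int_0^{t'}\mathcal T(t'-s)\big[\mathbf 1_E\,e^{-\Lambda_{t'}}Q^+\big](s)\,ds.
\end{equation}

\begin{proposition}
\label{prop:escape}
If $E$ is a source at time $t$ and scale $r$, then
\[
\nm{g_E}_{L^3(\Omega\times\R^3)}^3\geq e^{-A^C}\Big(1+\frac{t'-t}r\Big)^{-1/2}.
\]
\end{proposition}

\begin{proof}
We first bound the mean $\overline\Lambda$ of $\Lambda_{t'}$ over $E$, by
integrating over the whole box $\mathcal B$. Split the integral that defines
$\Lambda_{t'}$ at $\tau=r$.

For $\tau\leq r$, integrate first in $y$. Since $\nu\lesssim Rb$ for $|v|\leq R$,
H\"older's inequality gives
\[
\int_{B(x,Rr)}\nu(s+\tau,y+\tau v,v)\,dy\lesssim RA(Rr)^2.
\]
So this part has integral $\lessapprox r^4$ over $\mathcal B$. For $\tau\geq r$,
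integrate first in $v$ and use Lemma \ref{lem:depth} with $H=t'-s\leq t'-t+Lr$.
Dividing by $|E|\geq r^4/R$, we find
\[
\overline\Lambda\leq A^C+CLR^4\Big[\varepsilon\log\Big(1+L+\frac{t'-t}r\Big)
+\Big(\frac A\varepsilon\Big)^C\Big].
\]
We take $\varepsilon$ with $CLR^4\varepsilon=\frac16$, so that
$\varepsilon^{-1}\lessapprox1$. Then
\begin{equation}
\label{eq:mean}
\overline\Lambda\leq\frac16\log\Big(1+\frac{t'-t}r\Big)+A^C.
\end{equation}

Free transport preserves measure, so Jensen's inequality gives
\[
\nm{g_E}_{L^1}=\int_Ee^{-\Lambda_{t'}}Q^+\,ds\,dy\,dv
\geq\frac{|E|}{Rr^2}\,e^{-\overline\Lambda}\gtrapprox r^2e^{-\overline\Lambda}.
\]
A characteristic that meets $\mathcal B$ lies in $B(x,Rr+LRr)\times B(0,R)$ at
time $t$. Hence $g_E$ vanishes outside a set of measure $\lessapprox r^3$. By
H\"older's inequality, $\nm{g_E}_{L^3}\gtrapprox e^{-\overline\Lambda}$, and
(\ref{eq:mean}) finishes the proof.
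\end{proof}

\section{The a priori bound}
\label{sec:apriori}

\subsection{The barrier.}

Let $\eta=\frac1{2L}$, so that $\eta\leq\frac1{4A}$. We define a right-continuous
length scale $r(t)$ on $[0,T)$ as follows. It starts at $r(0)=\eta$ and increases
with slope $\eta$. Each time the product $K(t)r(t)$ reaches $1$, the value of $r$
is halved, after which it increases again with slope $\eta$. Let
$t_1<t_2<\cdots$ be the jump times, and let $r_n$ be the left limit of $r$ at
$t_n$. Thus
\[
K(t_n)=\frac1{r_n},\qquad r(t_n)=\frac{r_n}2,\qquad
K(t)<\frac1{r(t)}\quad\text{for all }t.
\]
The construction starts because $K(0)r(0)\leq\frac14$. On a compact subinterval
of $[0,T)$, the function $K$ is uniformly continuous and $r$ stays between
$\min\big(\eta,1/(2\max K)\big)$ and $\eta(1+t)$. The product $Kr$ thus needs a
definite time to rise from $\frac12$ to $1$, and the jumps do not accumulate
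before $T$.

Since $r_n\leq\eta(1+t_n)$, (\ref{eq:standing}) gives $K_0(t_n)\leq1/(4r_n)$. If
$t_n-Lr_n\leq s<t_n$ and $s\geq0$, then $r(s)\geq r_n-\eta Lr_n=r_n/2$, so
$K(s)\leq2/r_n$. Proposition \ref{prop:source} now provides, for every $n$, a
source $E_n$ at time $t_n$ and scale $r_n$.

\subsection{Counting sources.}

For $t_n\leq t<T$ put
\[
w_n(t)=\Big(1+\frac{t-t_n}{r_n}\Big)^{-1/2}.
\]

\begin{proposition}
\label{prop:packing}
There is a number $P$ with $1\leq P\leq e^{A^C}$ such that, for all $t<T$,
\[
\sum_{t_n\leq t}w_n(t)\leq P.
\]
\end{proposition}

\begin{proof}
We first show that $\sum_n\mathbf 1_{E_n}\lessapprox1$. If $(s,y,v)\in E_n$, then
\[
\frac1R\leq a(s,y)\,r_n\leq2,\qquad s\leq t_n\leq s+Lr_n.
\]
For fixed $(s,y)$, the first condition confines $r_n$ to $O(\log R)$ intervals of
the form $[\varrho,\frac32\varrho]$. Suppose that $m<n$ and that $r_m,r_n$ lie in
the same such interval. Between $t_m$ and $t_n$ the function $r$ rises from at
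most $\frac34\varrho$ to at least $\varrho$. Hence
$t_n-t_m\geq\varrho/(4\eta)=L\varrho/2$. The times in question lie in
$[s,s+\frac32L\varrho]$, so there are at most four for each interval. This proves
the claim.

Define $g_{E_n}$ by (\ref{eq:gE}) with $t'=t$. By the claim and (\ref{eq:exp}),
$\sum_{t_n\leq t}g_{E_n}\lessapprox f(t)$ pointwise. These functions are
non-negative, so
\[
\sum_{t_n\leq t}\nm{g_{E_n}}_{L^3}^3
\leq\Big\Vert\sum_{t_n\leq t}g_{E_n}\Big\Vert_{L^3}^3
\lessapprox\nm{f(t)}_{L^3}^3\leq A^3.
\]
Now apply Proposition \ref{prop:escape}.
\end{proof}

The first consequence is that the solution cannot linger at small scales.

\begin{lemma}
\label{lem:linger}
Let $D=9P^2/\eta^2$. If $r\leq\varrho$ on an interval $[t-H,t]\subset[0,T)$, then
$H\leq(D-1)\varrho$.
\end{lemma}

\begin{proof}
The total increase of $r$ on the interval is $\eta H$, so
\[
\eta H=r(t)-r(t-H)+\frac12\sum_{t-H<t_n\leq t}r_n.
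\]
For each $n$ in this sum, $r_n\leq\varrho$ and
\[
r_n=w_n(t)\big(r_n(r_n+t-t_n)\big)^{1/2}
\leq w_n(t)\,\varrho\Big(1+\frac H\varrho\Big)^{1/2}.
\]
With $h=H/\varrho$, Proposition \ref{prop:packing} gives
$\eta h\leq1+P(1+h)^{1/2}$. Hence $\eta(1+h)\leq3P(1+h)^{1/2}$, which is the
claim.
\end{proof}

\subsection{Conclusion.}

By Lemma \ref{lem:linger}, a descent to a small scale must be fast. Every scale
passed on the way then contributes a fixed amount to the sum in Proposition
\ref{prop:packing}.

\begin{theorem}
\label{thm:apriori}
There is a constant $C_*$, depending only on the kernel, such that under the
assumptions of Section \ref{ssec:standing},
\[
a(t,x)\leq K(t)\leq\exp\big(\exp(A^{C_*})\big)\qquad
\text{for all }0\leq t<T,\ x\in\Omega.
\]
\end{theorem}

\begin{proof}
Fix $t$, and let $J$ be the least non-negative integer with
$2^{-J}\eta\leq r(t)$. Let $\varrho=2^{-j}\eta$ with $0\leq j<J$. Then
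$r(0)\geq\varrho>r(t)$. As $r$ decreases only by jumps, there is a last index
$m=m(j)$ with $t_m\leq t$ and $r_m\geq\varrho$.

Since $r$ increases between jumps, $r<\varrho$ on $[t_m,t]$. In particular
$\varrho\leq r_m<2\varrho$, so different values of $j$ give different indices.
By Lemma \ref{lem:linger}, $t-t_m\leq(D-1)r_m$, that is,
$w_m(t)\geq D^{-1/2}$. Summing over $j$, Proposition \ref{prop:packing} gives
\[
J\leq PD^{1/2}\leq e^{A^C}.
\]
Finally $K(t)<1/r(t)\leq2^J/\eta$.
\end{proof}

\section{Proof of the main theorem: Part I}
\label{sec:partI}

Let $\alpha=1/(2C_*)$ and $\lambda(t)=\log\log\frac1{T^*-t}$. Suppose that
$T^*<\infty$ and that (\ref{eq:rate}) fails. In this section, constants may
depend on $f$. Restarting the solution at a time close to $T^*$, we may assume
that $T^*<e^{-e}$ and that
\[
\nm{b(t)}_{L^3(\Omega)}\leq C_1\lambda(t)^\alpha\qquad\text{for all }0\leq t<T^*.
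\]
Here $\lambda\geq1$ is increasing.

Given $t<T^*$, let $T=(t+T^*)/2$. The assumptions of Section
\ref{ssec:standing} hold on $[0,T)$, with $K_0$ a constant multiple of
$\nm{f_0}_N$ and with $A=C_2\lambda(T)^\alpha$. The constant $C_2$ does not
depend on $t$. As $t\to T^*$,
\[
\exp(A^{C_*})=\exp\big(C_2^{C_*}\lambda(T)^{1/2}\big)
=o\big(e^{\lambda(T)}\big)=o\Big(\log\frac1{T^*-t}\Big).
\]
By Theorem \ref{thm:apriori}, both $A$ and $\sup_{[0,t]}K$ are at most
$C(T^*-t)^{-1/8}$. Then (\ref{eq:cbound}) gives
\[
c(t,x)\leq C(T^*-t)^{-1/2}.
\]
The right side is integrable on $[0,T^*)$. By Lemma \ref{lem:gronwall},
$\nm{f(t)}_N$ stays bounded as $t\to T^*$. This contradicts Proposition
\ref{prop:lwp}.\qed

\section{Proof of the main theorem: Part II}
\label{sec:partII}

By Part One, $T^*=\infty$. In this section, constants may again depend on $f$.
The assumption on $f_0$ and (\ref{eq:disp}) give
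\begin{equation}
\label{eq:free}
\nm{\mathcal T(t)f_0(x,\cdot)}_{L^{3/2}_v}\lesssim(1+t)^{-2},\qquad
\big\Vert\jb v^{13/4}\mathcal T(t)f_0(x,\cdot)\big\Vert_{L^q_v}
\lesssim(1+t)^{-1-\delta}.
\end{equation}
So the assumptions of Section \ref{ssec:standing} hold with $T=\infty$,
$K_0=C(1+t)^{-2}$ and some $A$. Letting $V\to\infty$ in Lemma \ref{lem:mass}
shows that $\nm{f(t)}_{L^1}\leq\nm{f_0}_{L^1}$. Hence
\begin{equation}
\label{eq:L32}
\nm{a(t)}_{L^{3/2}_x}\leq\nm{f(t)}_{L^1}^{1/2}\nm{f(t)}_{L^3}^{1/2}\lesssim1.
\end{equation}

We claim that $K(t)\to0$. By the definition of a source, for each $n$ there is a
time at which $a\geq1/(Rr_n)$ on a set of measure $\gtrsim r_n^3$. Then
(\ref{eq:L32}) gives $r_n^{3/2}\lesssim1$, so $r_n\leq\varrho_0$ for some
$\varrho_0$ independent of $n$. By Lemma \ref{lem:linger}, $r$ exceeds
$\varrho_0$ at some time, and after that time no jump is possible. Thus
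$r(t)\to\infty$, which proves the claim.

Next we show that $K$ is integrable. By H\"older's inequality and
(\ref{eq:L32}),
\[
\nm{G(s)}_{L^{3/2}_x}\lesssim\nm{a(s)}_{L^3_x}^{1+\delta}
\lesssim K(s)^{\frac{1+\delta}2},\qquad
\nm{G(s)}_{L^q_x}\lesssim K(s)\nm{a(s)}_{L^{3/2}_x}^\delta\lesssim K(s).
\]
With $\tau=t-s$, the bounds (\ref{eq:disp}) and (\ref{eq:near}) give
\[
I(s;t,x)\lesssim\min\Big(K(s)^{1+\delta}\tau^{\delta-1},\
K(s)^{\frac{1+\delta}2}\tau^{-2}\Big).
\]
Splitting at $\tau=K(s)^{-1/2}$, we see that the integral of the right side over
$\tau\in(0,\infty)$ is $\lesssim K(s)^{1+\delta/2}$. Therefore
\[
\int_0^tK\,ds\lesssim1+\int_0^tK^{1+\delta/2}\,ds\qquad\text{for all }t.
\]
Since $K$ is continuous and tends to zero, it follows that $K\in L^1(0,\infty)$.

Now take the weighted $L^q_v$ norm of (\ref{eq:envelope}). By (\ref{eq:free}),
Lemma \ref{lem:disp} and the boundedness of $K$,
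\[
c(t,x)\leq m(t):=C(1+t)^{-1-\delta}
+C\int_0^tK(s)\min\big((t-s)^{\delta-1},(t-s)^{-1-\delta}\big)\,ds.
\]
The function $m$ is integrable on $(0,\infty)$, so Lemma \ref{lem:gronwall} gives
$\sup_t\nm{f(t)}_N<\infty$. Finally, Lemma \ref{lem:tail} and (\ref{eq:holder})
give $\nm{Q^\pm(f,f)(t)}_{N-1}\lesssim m(t)$. Hence $\mathcal T(-t)f(t)$
converges in $L^\infty_{N-1}$, and its limit $f_{+\infty}$ belongs to
$L^\infty_N$.\qed

\appendix

\section{Local well-posedness}
\label{app:lwp}

Results of the following type are known; see for instance \cite{Cao}. We include
a proof that covers both domains and all our kernels.

\begin{proposition}
\label{prop:lwp}
Let $N\geq N_0$, $f_0\geq0$ and $\nm{f_0}_N\leq M$. There is a unique solution on
$[0,(C_NM)^{-1})$. Consequently there is a unique maximal solution, and
$\nm{f(t)}_N\to\infty$ as $t\to T^*$ if $T^*<\infty$.
\end{proposition}

\begin{proof}
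Let $f^0=0$, and define $f^{n+1}\geq0$ by integrating
\[
(\partial_t+v\cdot\nabla_x+\nu_{f^n})f^{n+1}=Q^+(f^n,f^n),\qquad f^{n+1}(0)=f_0,
\]
along characteristics. If $\nm{f^n}_N\leq2M$ on $[0,T_0]$, then Lemma
\ref{lem:tail} gives
\[
\jb v^NQ^+(f^n,f^n)\leq\tfrac12M\nu_{f^n}+C_NM^2.
\]
Hence $\nm{f^{n+1}}_N\leq\frac32M+C_NM^2T_0\leq2M$, provided $MT_0$ is small.

Let $u^n=f^{n+1}-f^n$ and $\bar f^n=\frac12(f^n+f^{n-1})$. For $n\geq1$, $u^n$
vanishes at $t=0$ and satisfies
\[
(\partial_t+v\cdot\nabla_x+\nu_{\bar f^n})u^n
=Q^+(u^{n-1},\bar f^n)+Q^+(\bar f^n,u^{n-1})-\nu_{u^{n-1}}\bar f^{n+1}.
\]
Put $d_n=\sup_{t\leq T_0}\nm{u^n(t)}_{N-2}$. Apply Lemma \ref{lem:tail} to
$Q^>(|u^{n-1}|,\bar f^n)$ with exponent $N-2$, and to $Q^>(\bar f^n,|u^{n-1}|)$
with exponent $N$. Since $\nu_{|u^{n-1}|}\lesssim\jb vd_{n-1}$, the right side is
bounded in absolute value by
\[
\jb v^{2-N}d_{n-1}\big(\tfrac14\nu_{\bar f^n}+C_NM\big).
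\]
Thus $d_n\leq(\frac14+C_NMT_0)d_{n-1}\leq\frac12d_{n-1}$ when $MT_0$ is small.
The iterates converge in $L^\infty_{N-2}$ to a solution with $\nm f_N\leq2M$. The
same estimate, applied to the difference of two solutions on successive short
intervals, gives uniqueness.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ark} L. Arkeryd, \emph{$L^\infty$ estimates for the space-homogeneous
Boltzmann equation}, J. Stat. Phys. \textbf{31} (1983), 347--361.

\bibitem{Ars} D. Ars\'enio, \emph{On the global existence of mild solutions to
the Boltzmann equation for small data in $L^D$}, Comm. Math. Phys. \textbf{302}
(2011), 453--476.

\bibitem{BGS} J. Bedrossian, M. P. Gualdani and S. Snelson, \emph{Non-existence
of some approximately self-similar singularities for the Landau,
Vlasov--Poisson--Landau, and Boltzmann equations}, arXiv:2105.03942.

\bibitem{Bou} J. Bourgain, \emph{Global wellposedness of defocusing critical
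nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc.
\textbf{12} (1999), 145--171.

\bibitem{BF} A. Bressan and M. Fonte, \emph{On the blow-up for a discrete
Boltzmann equation in the plane}, arXiv:math/0403047.

\bibitem{Cao} C. Cao, \emph{Cutoff Boltzmann equation with polynomial
perturbation near Maxwellian}, J. Funct. Anal. \textbf{283} (2022), 109641.

\bibitem{Car} T. Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie
cin\'etique des gaz}, Almqvist \& Wiksell, Uppsala, 1957.

\bibitem{CaP} F. Castella and B. Perthame, \emph{Estimations de Strichartz pour
les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{322} (1996), 535--540.

\bibitem{CDP21} T. Chen, R. Denlinger and N. Pavlovi\'c, \emph{Small data global
well-posedness for a Boltzmann equation via bilinear spacetime estimates}, Arch.
Ration. Mech. Anal. \textbf{240} (2021), 327--381.

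\bibitem{CDP22} T. Chen, R. Denlinger and N. Pavlovi\'c, \emph{On an $L^2$
critical Boltzmann equation}, arXiv preprint, July 2022.

\bibitem{CSZ} X. Chen, S. Shen and Z. Zhang, \emph{Sharp global well-posedness
and scattering of the Boltzmann equation}, arXiv preprint, 2023.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for
Boltzmann equations: global existence and weak stability}, Ann. of Math.
\textbf{130} (1989), 321--366.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak,
\emph{$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward
uniqueness}, Russian Math. Surveys \textbf{58} (2003), 211--250.

\bibitem{GPV} I. M. Gamba, V. Panferov and C. Villani, \emph{Upper Maxwellian
bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech.
Anal. \textbf{194} (2009), 253--282.

\bibitem{GHS} W. Golding, C. Henderson and L. Silvestre, \emph{Pointwise bounds
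and obstructions to blowup for the Landau and Boltzmann equations},
arXiv:2605.20426.

\bibitem{Gro} H. Groemer, \emph{Geometric applications of Fourier series and
spherical harmonics}, Cambridge University Press, 1996.

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee and S. Park, \emph{A
kinetic concentration criterion for large-data Boltzmann dynamics},
arXiv:2610.12093.

\bibitem{HJKL} L.-B. He, J.-C. Jiang, H.-W. Kuo and M.-H. Liang, \emph{The $L^p$
estimate for the gain term of the Boltzmann collision operator and its
application}, arXiv:2404.05517.

\bibitem{HST} C. Henderson, S. Snelson and A. Tarfulea, \emph{Self-generating
lower bounds and continuation for the Boltzmann equation}, arXiv:2005.13668.

\bibitem{IS} C. Imbert and L. Silvestre, \emph{Global regularity estimates for
the Boltzmann equation without cut-off}, J. Amer. Math. Soc. \textbf{35} (2022),
625--703.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang and K. Zhou, \emph{On
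blow-up for the cut-off Boltzmann equation with very hard potentials},
arXiv:2611.02970.

\bibitem{KS} S. Kaniel and M. Shinbrot, \emph{The Boltzmann equation. I.
Uniqueness and local existence}, Comm. Math. Phys. \textbf{58} (1978), 65--84.

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Scattering for $\dot H^{1/2}$
bounded solutions to the cubic, defocusing NLS in 3 dimensions}, Trans. Amer.
Math. Soc. \textbf{362} (2010), 1937--1962.

\bibitem{Lions} P.-L. Lions, \emph{Compactness in Boltzmann's equation via
Fourier integral operators and applications. I}, J. Math. Kyoto Univ.
\textbf{34} (1994), 391--427.

\bibitem{Nie} A. Niesdroy, \emph{Global well-posedness of the Boltzmann equation
via bilinear estimates}, arXiv:2607.10143.

\bibitem{Ser} G. Seregin, \emph{A certain necessary condition of potential blow
up for Navier--Stokes equations}, Comm. Math. Phys. \textbf{312} (2012),
833--845.

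\bibitem{Tao} T. Tao, \emph{Quantitative bounds for critically bounded solutions
to the Navier--Stokes equations}, arXiv:1908.04958.

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere
Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}

\end{document}
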